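\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{situation}[theorem]{Situation}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Slopes and hyperquadratic continued fractions]
{Slopes under Frobenius on the projective line and applications to
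hyperquadratic continued fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Laurent series over a finite field is hyperquadratic if it is a
fractional linear transform of one of its Frobenius powers. Every cubic
series has this property. We show that the vector bundles which measure the
rational approximations to such a series are governed by a finite
automaton. Hence one can decide whether its partial quotients have bounded
degree, and one can compute its approximation exponent. Its Hankel
determinants form an automatic sequence, and its partial quotients, if
bounded, form a morphic sequence.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k=\FF_q$ be a finite field of characteristic $p$. An irrational series
$\alpha\in k((1/t))$ is called \emph{hyperquadratic}, or \emph{of class I}, if
$$\alpha=\frac{A\alpha^r+B}{C\alpha^r+D}\,,\qquad
A,B,C,D\in k[t],\quad AD-BC\neq0\,,$$
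for some power $r>1$ of $p$. This paper concerns two problems on the
continued fraction $\alpha=[a_0,a_1,a_2,\ldots]$ of such a series. The first
is to tell whether the degrees of the $a_j$ are bounded. The second is to
say what kind of sequence the $a_j$ form. We solve both for all
hyperquadratic series.

The first problem goes back to Baum and Sweet \cite{baumsweet}, who found a
cubic series over $\FF_2$ with bounded partial quotients, and to Mills and
Robbins \cite{millsrobbins}, who gave a method for generating the $a_j$ from
the equation and found examples in odd characteristic. One sufficiently
large partial quotient produces larger and larger ones, so unboundedness is
eventually detected by computation, see \cite{millsrobbins} and
\cite{voloch}. De Mathan \cite{demathan} proved that the approximation
exponent is always rational. Boundedness, on the other hand, has been proved
for particular series and families, and we know of no earlier procedure that
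certifies it in general. For instance, the computer search of Robbins
\cite{robbins} produced cubics whose partial quotients appear to be bounded,
without a proof.

As to the second problem, Mend\`es France asked whether the partial quotients
of an algebraic series form an automatic sequence when they take finitely
many values. This holds for the examples of Mills and Robbins in odd
characteristic, see \cite{abs}. It fails for the cubic of Baum and Sweet,
whose partial quotients are morphic but not automatic by Mkaouar
\cite{mkaouar}. The expansion is known explicitly when $AD-BC$ is constant,
see \cite{schmidt} and \cite{thakur}. Lasjaunias and Yao \cite{lasjauniasyao}
studied families in which the leading coefficients of the $a_j$ are
automatic. For quadratic series Han \cite{han} proved that the Hankel
determinants are ultimately periodic.

Our approach is to follow a sequence of vector bundles $\shE_n$ on $\PP^1$.
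The maximal slope of $\shE_n$ is the distance from $n$ to the nearest degree
of a denominator of a convergent. The equation for $\alpha$ shows that
$\shE_{rn+i}$ is a bounded modification of the Frobenius pull-back of
$\shE_n$. To carry out the modification one needs a level structure on
$\shE_n$, and part of the level is lost in doing so. But Frobenius multiplies
the level by $r$, so one fixed level is enough for all $n$. Sections
\ref{sectionslope} and \ref{sectiontransition} develop this in arbitrary
rank. In section \ref{sectionranktwo} we show that in rank two a finite
amount of information also suffices for very unstable bundles. A related use
of finitely many classes under Frobenius occurs in the theory of $p$-fractals
of Monsky and Teixeira \cite{monskyteixeira}.

Section \ref{sectionfraction} contains the translation into continued
fractions. In section \ref{sectiondecide} we give an explicit finite test for
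bounded partial quotients (Theorem \ref{decide}) and show that the
approximation exponent can be computed (Theorem \ref{exponent}).

In section \ref{sectionautomata} we prove that the Hankel determinants of
every hyperquadratic series form a $p$-automatic sequence (Theorem
\ref{hankel}). The leading coefficients of the $a_j$ always form a morphic
sequence, and so do the $a_j$ themselves if their degrees are bounded
(Theorem \ref{morphic}). If the degrees are ultimately periodic, for example
all equal to one, then the question of Mend\`es France has a positive answer
(Corollary \ref{mendesfrance}).

The last section \ref{sectionlittlewood} uses bundles of higher rank. We show
that one can decide whether a given pair of quadratic series satisfies the
analogue of Littlewood's conjecture (Theorem \ref{littlewood}). We do not
settle that conjecture. Nor do we settle the two problems above for algebraic
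series which are not hyperquadratic.

\section{Slopes and level structures}
\label{sectionslope}

Put $K=k((1/t))$. For $x\in K$ we write $\deg x$ for the degree in $t$, with
$\deg0=-\infty$, and $\lc(x)$ for the leading coefficient. Let
$O=\{x\in K:\deg x\le0\}$. The degree of a vector or a matrix is the largest
degree of its entries, so that $\deg(XY)\le\deg X+\deg Y$. Vectors are
columns. A vector in $k[t]^\rho$ is \emph{primitive} if its entries are
coprime.

A matrix $g\in\SL_\rho(K)$ defines a vector bundle $\shE(g)$ of rank $\rho$
and degree zero on $\PP^1_k$, by gluing the module $k[t]^\rho$ to the lattice
$g^{-1}O^\rho$ at infinity. The sections of $\shE(g)\otimes\shO(m)$ are the
$v\in k[t]^\rho$ with $\deg(gv)\le m$. Thus the maximal slope of $\shE(g)$ is
$$\mu(g)=-\min\{\deg(gv):\ 0\neq v\in k[t]^\rho\}\,.$$
We call $\mu(g)$ the \emph{slope} of $g$. A vector which attains the minimum
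is called \emph{minimal}; it is necessarily primitive.

Vector bundles on $\PP^1$ split into line bundles. We use this in the matrix
form given by the reduction theory of \cite{mahler}: every $g\in\SL_\rho(K)$
can be written as
\begin{equation}
\label{splitting}
g=u\,\diag(t^{-e_1},\ldots,t^{-e_\rho})\,\gamma\,,\qquad
u\in\SL_\rho(O),\quad\gamma\in\SL_\rho(k[t])\,,
\end{equation}
with integers $e_1\ge\ldots\ge e_\rho$ of sum zero. Here $e_1=\mu(g)$.

\begin{definition}
Fix an integer $c\ge1$ and a polynomial $\Delta\neq0$. Put
$$U=\{u\in\SL_\rho(O):\deg(u-1)\le-2c\}\,,\qquad
\Gamma=\{\gamma\in\SL_\rho(k[t]):\gamma\equiv1\bmod\Delta\}\,.$$
The \emph{state} of $g\in\SL_\rho(K)$ is the double coset $Ug\Gamma$.
\end{definition}

The state records $\shE(g)$ together with a trivialization along the zero
scheme of $\Delta$ and along the divisor $2c\cdot\infty$. The slope depends
only on the state.

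\begin{lemma}
\label{count}
The number of states of slope $\le c$ is at most
$$S=(\rho c+1)^{\rho-1}\,q^{\rho^2(2c+\deg\Delta)}\,.$$
\end{lemma}
\begin{proof}
Write $g$ as in \eqref{splitting}. If $e_1\le c$, then all $e_i$ lie between
$-(\rho-1)c$ and $c$, and the last is determined by the others. The state is
determined by the $e_i$, by $u$ modulo $t^{-2c}O$, and by $\gamma$ modulo
$\Delta$.
\end{proof}

\begin{lemma}
\label{unique}
Let $\rho=2$ and $\mu(g)>0$. Then the minimal vector is unique up to
$k^\times$, and every primitive $v$ with $\deg(gv)\le0$ is minimal.
\end{lemma}
\begin{proof}
Let $v_0$ be minimal. The polynomial $\det(v,v_0)=\det(gv,gv_0)$ has negative
degree, so it vanishes. Since both vectors are primitive, $v\in k^\times v_0$.
\end{proof}

\section{Transitions under Frobenius}
\label{sectiontransition}

If $r$ is a power of $q$, then $X^{(r)}$ denotes the matrix or vector obtained
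by raising each entry of $X$ to the power $r$. This operation respects sums
and products, fixes $k$, and multiplies degrees by $r$.

\begin{situation}
\label{transitionsit}
Let $r>1$ be a power of $q$. Let $M$ be a $\rho\times\rho$ matrix over $k[t]$
with determinant $\Delta\neq0$. Let $h_i$, $i\in I$, be finitely many
$\rho\times\rho$ matrices over $K$ with determinant $\Delta$, and let $c\ge1$
be an integer such that
$$\deg h_i\le(r-1)c\quad\mbox{and}\quad\deg h_i^{-1}\le(r-1)c
\quad\mbox{for all }i\in I\,.$$
States and the number $S$ refer to these $c$ and $\Delta$. The
\emph{transitions} are the maps
$$\Phi_i:\SL_\rho(K)\longrightarrow\SL_\rho(K)\,,\qquad
\Phi_i(g)=h_i\,g^{(r)}M^{-1}\,.$$
\end{situation}

Geometrically, $\Phi_i$ takes the Frobenius pull-back of $\shE(g)$ and
modifies it at infinity and at the zeros of $\Delta$.

\begin{proposition}
\label{transition}
In Situation {\rm\ref{transitionsit}} the following hold for every $g$ and $i$.
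\begin{enumerate}
\item[(i)] The state of $\Phi_i(g)$ depends only on $i$ and the state of $g$.
\item[(ii)] $\mu(\Phi_i(g))-c\ \ge\ r\,(\mu(g)-c)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) For $u\in U$ and $\gamma\in\Gamma$ we have
$$\Phi_i(ug\gamma)=\big(h_iu^{(r)}h_i^{-1}\big)\,\Phi_i(g)\,
\big(M\gamma^{(r)}M^{-1}\big)\,.$$
Both outer factors have determinant one. The first lies in $U$, because
$$\deg\big(h_i(u-1)^{(r)}h_i^{-1}\big)\le2(r-1)c-2rc=-2c\,.$$
For the last write $\gamma=1+\Delta X$ with $X$ over $k[t]$. Then
$$M\gamma^{(r)}M^{-1}=1+\Delta^{r-1}MX^{(r)}\adj(M)\,,$$
which lies in $\Gamma$ since $r\ge2$.

(ii) Let $v$ be minimal for $g$. Then $Mv^{(r)}$ is a nonzero polynomial
vector, and $\Phi_i(g)Mv^{(r)}=h_i(gv)^{(r)}$ has degree at most
$(r-1)c-r\mu(g)$.
\end{proof}

We call $\Phi_{i_l}\circ\cdots\circ\Phi_{i_1}(g)$ a \emph{descendant} of $g$
of depth $l\ge0$.

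\begin{theorem}
\label{criterion}
In Situation {\rm\ref{transitionsit}} the following conditions on
$g\in\SL_\rho(K)$ are equivalent.
\begin{enumerate}
\item[(i)] The slopes of the descendants of $g$ are bounded.
\item[(ii)] All descendants of $g$ have slope $\le c$.
\item[(iii)] All descendants of $g$ of depth $\le S$ have slope $\le c$.
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition \ref{transition}(ii) gives (i) $\Rightarrow$ (ii), and (ii)
implies the other two conditions. Suppose that (ii) fails, and choose a
shortest word $i_1,\ldots,i_l$ which leads to a slope $>c$. Its $l$ proper
initial segments lead to states of slope $\le c$. If two of these states were
equal, then by Proposition \ref{transition}(i) we could delete the letters
between them without changing the final state. So they are distinct, and
$l\le S$ by Lemma \ref{count}. Thus (iii) fails.
\end{proof}

\section{Unstable bundles of rank two}
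\label{sectionranktwo}

In this section we assume Situation \ref{transitionsit} with $\rho=2$. There
are infinitely many states of slope $>c$. For these we keep only the position
of the destabilizing line bundle in the level structure.

\begin{definition}
\label{defreduced}
If $\mu(g)\le c$, the \emph{reduced state} $\sigma(g)$ is the state of $g$.
If $\mu(g)>c$, choose a minimal vector $v$ and put $z=t^{\mu(g)}gv$, so that
$\deg z=0$. Then $\sigma(g)$ is the pair
$$(\,v\bmod\Delta\,,\ z\bmod t^{-2c}O^2\,)\,,$$
taken up to a common factor in $k^\times$.
\end{definition}

This is well defined by Lemma \ref{unique}. Replacing $g$ by $ug\gamma$, with
$u\in U$ and $\gamma\in\Gamma$, replaces $(v,z)$ by $(\gamma^{-1}v,uz)$.
Hence $\sigma(g)$ depends only on the state of $g$. There are at most
$q^{2(2c+\deg\Delta)}\le S$ pairs, so the set $\Sigma$ of reduced states has
at most $2S$ elements.

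\begin{theorem}
\label{automaton}
For each $i\in I$ there are maps $f_i:\Sigma\to\Sigma$ and
$w_i:\Sigma\to\mathbb{Z}$ such that, for all $g\in\SL_2(K)$,
$$\sigma(\Phi_i(g))=f_i(\sigma(g))\quad\mbox{and}\quad
\mu(\Phi_i(g))=r\mu(g)+w_i(\sigma(g))\,.$$
\end{theorem}
\begin{proof}
For $\mu(g)\le c$ this follows from Proposition \ref{transition}(i). Suppose
that $\mu=\mu(g)>c$. Then $g'=\Phi_i(g)$ also has slope $>c$, by Proposition
\ref{transition}(ii). Let $v$ and $z$ be as in Definition \ref{defreduced}.

Let $b$ be the monic greatest common divisor of the entries of $Mv^{(r)}$,
and put $v'=b^{-1}Mv^{(r)}$. The vector $v^{(r)}$ is primitive and
$\adj(M)Mv^{(r)}=\Delta v^{(r)}$, so $b$ divides $\Delta$. The class of $v$
modulo $\Delta$ determines $Mv^{(r)}$ modulo $\Delta^r$. It therefore
determines $b$, and also $v'$ modulo $\Delta$.

Put $y=h_iz^{(r)}$. From $\deg z^{(r)}=0$ and the bounds on $h_i^{\pm1}$ we get
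$|\deg y|\le(r-1)c$. Now
$$g'v'=t^{-r\mu}\,b^{-1}y$$
has negative degree. By Lemma \ref{unique} the primitive vector $v'$ is
minimal for $g'$. Consequently
$$\mu(g')=r\mu+\deg b-\deg y\,,\qquad
z':=t^{\mu(g')}g'v'=t^{\deg b-\deg y}\,b^{-1}y\,.$$
If $z$ is changed by a vector of degree $\le-2c$, then $y$ changes by a vector
of degree at most
$$(r-1)c-2rc=-(r-1)c-2c\le\deg y-2c\,.$$
This affects neither $\deg y$ nor the class of $z'$ modulo $t^{-2c}O^2$.
Finally, multiplying $(v,z)$ by $\lambda\in k^\times$ multiplies $(v',z')$ by
$\lambda^r=\lambda$. So $\sigma(g)$ determines $\sigma(g')$ and
$\mu(g')-r\mu$.
\end{proof}

The next notion will allow us to read off partial quotients from reduced
states. For a polynomial $a\neq0$ and $m\ge1$ let $\tau_m(a)$ be the list of
its first $\min(m,1+\deg a)$ coefficients, starting with the leading one.

\begin{definition}
A \emph{peak vector} of $g\in\SL_2(K)$ is a primitive $v\in k[t]^2$ such that
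the entries $x,y$ of $gv$ are nonzero and satisfy
$$\deg y-\deg x\in\{0,1\}\quad\mbox{and}\quad\deg x+\deg y<0\,.$$
In this case let $\tilde a$ be the polynomial part of $\lc(xy)/(xy)$, and put
$$\pi_m(g)=\big(\lc(y)/\lc(x)\,,\ \tau_m(\tilde a)\big)\,.$$
If $g$ has no peak vector, put $\pi_m(g)=\emptyset$.
\end{definition}

A peak vector has $\deg x\le-1$ and $\deg y\le0$. The determinant of two peak
vectors therefore has negative degree, and they agree up to $k^\times$. So
$\pi_m(g)$ is well defined.

\begin{lemma}
\label{peakstate}
If $m\le c$, then $\pi_m(g)$ depends only on $\sigma(g)$.
\end{lemma}
\begin{proof}
Let $v$ be a peak vector of $g$, and let $u\in U$, $\gamma\in\Gamma$. The
vector $(ug\gamma)(\gamma^{-1}v)=ugv$ differs from $gv$ by a vector of degree
at most $\deg x+1-2c\le\deg x-m$. So the degrees and the first $m$
coefficients of both entries are unchanged. This shows that $\pi_m(g)$ depends
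only on the state, which settles the case $\mu(g)\le c$.

Let $\mu(g)>c$. By Lemma \ref{unique} only a minimal vector can be a peak
vector. It is one exactly when $z=(z_1,z_2)$ has $\deg z_2=0$ and
$\deg z_1\in\{0,-1\}$. This condition can be read from $z$ modulo
$t^{-2c}O^2$. If it holds, so can the first $m$ coefficients of $z_1$ and
$z_2$, since $2c\ge m+1$. As $\deg\tilde a\ge2\mu(g)>m$, these coefficients
determine $\pi_m(g)$.
\end{proof}

\section{Vector bundles corresponding to continued fractions}
\label{sectionfraction}

Let $\alpha\in K$ be irrational, that is $\alpha\notin k(t)$. We use the
standard facts on its continued fraction, for which see \cite{schmidt}. Let
$P_j/Q_j$, $j\ge0$, be the convergents, normalized by $Q_{-1}=0$, $Q_0=1$ and
$Q_{j+1}=a_{j+1}Q_j+Q_{j-1}$. Put
$$d_j=\deg Q_j\,,\qquad\calD=\{d_0,d_1,\ldots\}\,,\qquad
L_j=Q_j\alpha-P_j\,.$$
Then $d_0=0$ and $\deg a_{j+1}=d_{j+1}-d_j\ge1$. With
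$\alpha_{j+1}=[a_{j+1},a_{j+2},\ldots]$ one has
\begin{equation}
\label{product}
\frac{(-1)^j}{Q_jL_j}=\alpha_{j+1}+\frac{Q_{j-1}}{Q_j}\,.
\end{equation}
So the left side has polynomial part $a_{j+1}$, and $\deg L_j=-d_{j+1}$.
Writing $\lambda_j=\lc(Q_j)$ and $\varepsilon_j=\lc(L_j)/\lc(Q_j)$, we also get
\begin{equation}
\label{leading}
\lambda_0=1\,,\qquad\lambda_{j+1}=\frac{(-1)^j}{\varepsilon_j\lambda_j}\,,
\qquad\lc(a_{j+1})=\frac{\lambda_{j+1}}{\lambda_j}\,.
\end{equation}
Legendre's criterion says that $P/Q$ is a convergent whenever $Q\neq0$ and
$\deg Q+\deg(Q\alpha-P)<0$.

For $n\ge0$ define
$$Y=\begin{pmatrix}0&1\\-1&\alpha\end{pmatrix},\qquad
g_n=\diag(t^{-n},t^n)\,Y\in\SL_2(K)\,,\qquad\shE_n=\shE(g_n)\,.$$
Thus $g_n$ sends $(P,Q)$ to $(t^{-n}Q,\ t^n(Q\alpha-P))$. Put
$m_j=\lceil(d_j+d_{j+1})/2\rceil$, so that $d_j<m_j\le d_{j+1}$.

\begin{lemma}
\label{dictionary}
For $n\ge0$ and $m\ge1$ the following hold.
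\begin{enumerate}
\item[(i)] $\mu(g_n)=\dist(n,\calD)$.
\item[(ii)] $g_n$ has a peak vector if and only if $n=m_j$ for some $j\ge0$,
and then
$$\pi_m(g_n)=\big(\varepsilon_j\,,\ \tau_m(a_{j+1}/\lc(a_{j+1}))\big)\,.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v_j=(P_j,Q_j)$. The entries of $g_nv_j$ have degrees $d_j-n$ and
$n-d_{j+1}$.

(i) Choose $j$ with $d_j\le n\le d_{j+1}$, and let $\delta=\dist(n,\calD)$.
Then $\deg(g_nv_j)=-\delta$. If $v\neq0$ had $\deg(g_nv)<-\delta$, then
$\det(v,v_j)$ would have negative degree. So $v$ would be a polynomial
multiple of $v_j$, which gives $\deg(g_nv)\ge-\delta$, a contradiction.

(ii) By Legendre's criterion a peak vector lies in $k^\times v_j$ for some $j$.
The vector $v_j$ is a peak vector exactly when $2n-d_j-d_{j+1}\in\{0,1\}$,
that is when $n=m_j$. Then $xy=Q_jL_j$, and the formula follows from
\eqref{product}.
\end{proof}

Now let $\alpha$ be hyperquadratic. Substituting the equation into itself
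repeatedly, we may assume that $r$ is a power of $q$. Subtracting $a_0$ gives
a series which satisfies an equation of the same kind and has the same partial
quotients $a_j$ for $j\ge1$. So the following is no restriction.

\begin{situation}
\label{hypersit}
Let $\alpha\in K$ be irrational with $\deg\alpha\le0$, and let $r>1$ be a
power of $q$. Suppose that $\alpha=(A\alpha^r+B)/(C\alpha^r+D)$, where
$$M=\begin{pmatrix}A&B\\C&D\end{pmatrix}$$
has entries in $k[t]$ and determinant $\Delta\neq0$. Let $\eta\ge1$ be an
integer with $\deg M\le\eta$, and let $c\ge\eta+1$ be an integer. Put
$\theta=C\alpha^r+D$ and
$$h_i=\diag(\theta t^{-i},\ \Delta\theta^{-1}t^i)\,,\qquad
i\in I=\{0,\ldots,r-1\}\,.$$
\end{situation}

\begin{proposition}
\label{recursion}
The data of {\rm\ref{hypersit}} satisfy the conditions of
{\rm\ref{transitionsit}}. For all $n\ge c$ and $i\in I$ the matrices
$g_{rn+i}$ and $\Phi_i(g_n)$ have the same state.
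\end{proposition}
\begin{proof}
The equation for $\alpha$ gives $A-C\alpha=\Delta/\theta$ and
$D\alpha-B=\Delta\alpha^r/\theta$. In particular $\theta$ and $\Delta/\theta$
have degree $\le\eta$. Hence $\deg h_i\le\eta+r-1\le(r-1)c$. The same bound
holds for $h_i^{-1}=\Delta^{-1}\adj(h_i)$.

The two identities also show that
$$YM=\begin{pmatrix}\theta&-C\\0&\Delta/\theta\end{pmatrix}Y^{(r)}\,.$$
Therefore
$$g_{rn+i}
=\begin{pmatrix}\theta t^{-i}&-Ct^{-2rn-i}\\0&\Delta\theta^{-1}t^i\end{pmatrix}
g_n^{(r)}M^{-1}
=\begin{pmatrix}1&-C\theta\Delta^{-1}t^{-2(rn+i)}\\0&1\end{pmatrix}
\Phi_i(g_n)\,.$$
For $n\ge c$ the upper right entry of the last matrix has degree at most
$2\eta-4c\le-2c$. So this matrix belongs to $U$.
\end{proof}

Every integer $n\ge c$ arises from a unique $n_0$ with $c\le n_0<rc$ by
appending digits in base $r$. By Propositions \ref{recursion} and
\ref{transition}(i), the matrix $g_n$ has the same state as the descendant of
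$g_{n_0}$ given by these digits.

\section{Applications to continued fractions: deciding boundedness}
\label{sectiondecide}

In statements about algorithms, a series is given by its equation together
with an initial segment which distinguishes it from the other roots. Then its
coefficients can be computed, and hence so can its partial quotients and each
number $\dist(n,\calD)$.

\begin{theorem}
\label{decide}
Let $\alpha$, $r$ and $\eta$ be as in {\rm\ref{hypersit}}, and put
$N=(\eta+1)\,r^{\,1+q^{17\eta+10}}$. The following are equivalent.
\begin{enumerate}
\item[(i)] The partial quotients of $\alpha$ have bounded degree.
\item[(ii)] $\dist(n,\calD)\le\eta+1$ for all integers $n\ge\eta+1$.
\item[(iii)] $\dist(n,\calD)\le\eta+1$ for all integers $n$ with
$\eta+1\le n<N$.
\end{enumerate}
In particular, it is decidable whether a hyperquadratic series has bounded
partial quotients.
\end{theorem}
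\begin{proof}
Take $c=\eta+1$. Since $\deg\Delta\le2\eta$, we have
$$S\le(2\eta+3)\,q^{16\eta+8}\le q^{17\eta+10}\,.$$
By Lemma \ref{dictionary}(i), condition (i) says that the slopes $\mu(g_n)$
are bounded. Apply Theorem \ref{criterion} to each $g_{n_0}$ with
$c\le n_0<rc$. The descendants of these matrices have exactly the states of
the $g_n$ with $n\ge c$. Those of depth $\le S$ correspond to integers
$n<cr^{S+1}\le N$.
\end{proof}

\begin{example}
\label{cubic}
Every irrational $\alpha\in K$ of degree at most three over $k(t)$ is
hyperquadratic. Indeed $1,\alpha,\alpha^q,\alpha^{q+1}$ satisfy a nontrivial
relation
$$C\alpha^{q+1}+D\alpha-A\alpha^q-B=0$$
over $k[t]$. If $AD-BC=0$, this relation factors and makes $\alpha$ or
$\alpha^q$ rational. That is impossible, because $\alpha^q=\alpha(t^q)$ is
rational only if $\alpha$ is. So Theorem \ref{decide} applies to all cubic
series over all finite fields. It reduces the cases left open in
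\cite{robbins} to a finite computation, which we have not carried out. The
bound $N$ is not meant to be practical.
\end{example}

The \emph{approximation exponent} of $\alpha$ is
$$\nu(\alpha)=\limsup_{\deg Q\to\infty}\frac{-\deg(\alpha-P/Q)}{\deg Q}
=1+\limsup_{j\to\infty}\frac{d_{j+1}}{d_j}\,.$$
For algebraic $\alpha$ it is finite by Liouville's inequality. The rationality
in the next theorem is due to de Mathan \cite{demathan}. The new point is that
the computation terminates in all cases, including $\nu(\alpha)=2$.

\begin{theorem}
\label{exponent}
There is an algorithm which computes the rational number $\nu(\alpha)$ for
every hyperquadratic series $\alpha$.
\end{theorem}
\begin{proof}
Assume Situation \ref{hypersit}. On the interval $[d_j,d_{j+1}]$, $j\ge1$, the
function $\dist(x,\calD)/x$ has maximum $(d_{j+1}-d_j)/(d_{j+1}+d_j)$. Hence
$$E:=\limsup_{n\to\infty}\frac{\mu(g_n)}{n}=1-\frac{2}{\nu(\alpha)}\,,$$
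and it is enough to compute $E$.

Let $\Omega$ be the compact space of sequences $\omega=(n_0;i_1,i_2,\ldots)$
with $c\le n_0<rc$ and $i_l\in I$. Put $n_l=rn_{l-1}+i_l$ and
$\sigma_l=\sigma(g_{n_l})$. By Proposition \ref{recursion} and Theorem
\ref{automaton} we have $\sigma_l=f_{i_l}(\sigma_{l-1})$, and the quotients
$\mu(g_{n_l})/r^l$ and $n_l/r^l$ converge uniformly on $\Omega$ to
$$F(\omega)=\mu(g_{n_0})+\sum_{l\ge1}w_{i_l}(\sigma_{l-1})\,r^{-l}
\quad\mbox{and}\quad G(\omega)=n_0+\sum_{l\ge1}i_l\,r^{-l}\,.$$
Since $G\ge c$, it follows that $E=\max_\Omega F/G$. Equivalently,
$\max_\Omega(F-EG)=0$.

We now use the usual argument of dynamic programming. For $\sigma\in\Sigma$
let $V(\sigma)$ be the maximum of
$\sum_{l\ge1}(w_{i_l}(\sigma_{l-1})-Ei_l)r^{-l}$ over all digit sequences,
starting from $\sigma_0=\sigma$. Then
$$rV(\sigma)=\max_{i\in I}\big(w_i(\sigma)-Ei+V(f_i(\sigma))\big)\,.$$
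Choose a maximizing digit for each $\sigma$. Iterating the identity shows that
these choices attain $V$ from every starting point. So $E$ is attained at some
$\omega$ in which $i_l$ is a function of $\sigma_{l-1}$. Its digits are
ultimately periodic, with preperiod and period at most $2S$.

Only finitely many $\omega\in\Omega$ have digits of this kind, and $E$ is the
largest value of $F/G$ among them. For each of them, the pairs formed by
$\sigma_l$ and the position of $l$ in the digit pattern are the orbit of a
self-map of a set with at most $8S^2$ elements. So the integers
$w_{i_l}(\sigma_{l-1})=\mu(g_{n_l})-r\mu(g_{n_{l-1}})$ are periodic for
$l>8S^2$, with a period dividing $(8S^2)!$. Thus $F(\omega)$ and $G(\omega)$
are rational numbers which can be computed from finitely many values of
$\dist(n,\calD)$.
\end{proof}

\section{Applications to continued fractions: automatic and morphic sequences}
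\label{sectionautomata}

A sequence $(x_n)_{n\ge0}$ is \emph{$r$-automatic} if $x_n=\varphi(y_n)$ for a
sequence $(y_n)$ in a finite set such that $y_{rn+i}$ is a function of $y_n$
and $i$, for all $n\ge0$ and $0\le i<r$. It is \emph{morphic} if it is the
letter-by-letter image of an infinite word generated by iterating a
substitution on a finite alphabet. A \emph{transducer} is a deterministic
machine with finite memory which reads a sequence letter by letter and writes
a finite word, possibly empty, at each step. We need the following results
from \cite{allouche}.
\begin{enumerate}
\item[(A)] For a power $r>1$ of $p$, the $r$-automatic and the $p$-automatic
sequences are the same (\S6.6), and they are morphic (Cobham, \S6.3).
\item[(B)] A transducer which writes exactly one letter at each step maps
$p$-automatic sequences to $p$-automatic sequences (Cobham, \S6.9).
\item[(C)] Any transducer maps a morphic sequence to a finite word or to a
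morphic sequence (Dekking, \S7.9).
\item[(D)] The class of $p$-automatic sequences is closed under restriction to
arithmetic progressions, under interleaving finitely many sequences, and under
prefixing a finite word (\S6.8).
\end{enumerate}

Let $\chi$ denote the characteristic function of $\calD$.

\begin{proposition}
\label{automatic}
For hyperquadratic $\alpha$ and every $m\ge1$, the sequence
$(\chi(n),\pi_m(g_n))_{n\ge0}$ is $p$-automatic.
\end{proposition}
\begin{proof}
By Lemma \ref{dictionary} the sequence does not depend on $a_0$. So we may
assume Situation \ref{hypersit}, with $c\ge m$. Put
$y_n=(\sigma(g_n),\min(n,c))$. If $n<c$, then $y_n$ determines $n$ and hence
$y_{rn+i}$. If $n\ge c$, then $y_{rn+i}=(f_i(\sigma(g_n)),c)$ by Proposition
\ref{recursion} and Theorem \ref{automaton}. Now $\chi(n)=1$ means
$\mu(g_n)=0$, which can be read from $\sigma(g_n)$. So can $\pi_m(g_n)$, by
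Lemma \ref{peakstate}. The claim follows from (A).
\end{proof}

Write $\alpha=a_0+\sum_{l\ge1}s_lt^{-l}$ with $s_l\in k$. The \emph{Hankel
determinants} of $\alpha$ are $H_0=1$ and $H_n=\det(s_{a+b+1})_{0\le a,b<n}$.

\begin{theorem}
\label{hankel}
The Hankel determinants $(H_n)_{n\ge0}$ of a hyperquadratic series form a
$p$-automatic sequence in $k$.
\end{theorem}
\begin{proof}
We have $H_n=0$ for $n\notin\calD$, and
\begin{equation}
\label{hankelformula}
H_{d_{j+1}}=(-1)^{e(e-1)/2}\,\varepsilon_j^{\,e}\,H_{d_j}\,,\qquad
e=d_{j+1}-d_j\,.
\end{equation}
This is known, compare \cite{han}; here is the argument in our notation. Let
$\langle f,f'\rangle$ be the coefficient of $t^{-1}$ in $ff'\alpha$. Then $H_n$
is the Gram determinant of any monic polynomials of degrees $0,\ldots,n-1$.
Use the polynomials $t^aQ_j/\lambda_j$ with $0\le a<d_{j+1}-d_j$. The value
$\langle Q_j/\lambda_j,t^l\rangle$ is $0$ for $l<d_{j+1}-1$ and $\varepsilon_j$
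for $l=d_{j+1}-1$. Hence the blocks belonging to different $j$ are orthogonal.
Within the block of $j$, the entry in position $(a,b)$ is $0$ for $a+b<e-1$ and
$\varepsilon_j$ for $a+b=e-1$. This gives \eqref{hankelformula}. An incomplete
block has a zero first row, so $H_n=0$ for $n\notin\calD$.

Consider a transducer which reads $(\chi(n),\pi_1(g_n))$. It stores the last
nonzero Hankel determinant, the number of steps since that determinant modulo
$4(q-1)$, and the last $\varepsilon_j$ it has read. By Lemma
\ref{dictionary}(ii) it reads $\varepsilon_j$ at the step $m_j$, and
$d_j<m_j\le d_{j+1}$. So by \eqref{hankelformula} it can write $H_n$ at step
$n$. Now apply Proposition \ref{automatic} and (B).
\end{proof}

\begin{theorem}
\label{morphic}
Let $\alpha=[a_0,a_1,\ldots]$ be hyperquadratic. Then $(\tau_m(a_j))_{j\ge1}$
is morphic for every $m\ge1$. In particular:
\begin{enumerate}
\item[(i)] The sequence $(\lc(a_j))_{j\ge1}$ is morphic.
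\item[(ii)] If the $a_j$ have bounded degree, then $(a_j)_{j\ge1}$ is morphic.
\end{enumerate}
\end{theorem}
\begin{proof}
Let a transducer read $(\pi_m(g_n))_{n\ge0}$. It stores $\lambda_j$ and the
parity of $j$, starting with $j=0$. On reading $\emptyset$ it does nothing. By
Lemma \ref{dictionary}(ii), the next letter other than $\emptyset$ consists of
$\varepsilon_j$ and $\tau_m(a_{j+1}/\lc(a_{j+1}))$. The transducer then finds
$\lambda_{j+1}$ and $\lc(a_{j+1})$ from \eqref{leading}, updates its memory,
and writes $\tau_m(a_{j+1})$. The output is infinite, so it is morphic by
Proposition \ref{automatic}, (A) and (C).

For (i) take $m=1$. For (ii) take $m>\max_j\deg a_j$, so that $\tau_m(a_j)$ is
the full list of coefficients of $a_j$.
\end{proof}

\begin{corollary}
\label{mendesfrance}
Let $\alpha$ be hyperquadratic, and suppose that $(\deg a_j)_{j\ge1}$ is
ultimately periodic. Then $(a_j)_{j\ge1}$ is $p$-automatic.
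\end{corollary}
\begin{proof}
Take $m>\max_j\deg a_j$, and let the transducer of the last proof write a blank
whenever it reads $\emptyset$. By (B) its output is $p$-automatic, and it has
the letter $a_{j+1}$ in position $m_j$. If $T$ is a period of the degrees, then
$m_{j+T}-m_j$ is constant for large $j$. So, apart from an initial segment,
$(a_j)$ is obtained by interleaving $T$ restrictions of this output to
arithmetic progressions. Apply (D).
\end{proof}

\begin{example}
The series of Baum and Sweet is the root of $t\alpha^3+\alpha+t=0$ in
$\FF_2((1/t))$. It satisfies $\alpha=t/(t\alpha^2+1)$. Its partial quotients
have degree at most two by \cite{baumsweet}, and they do not form an automatic
sequence by \cite{mkaouar}. So ``morphic'' cannot be replaced by ``automatic''
in Theorem \ref{morphic}(ii). The proofs above show where automaticity is
lost: the partial quotients are automatic when $a_{j+1}$ is placed at position
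$m_j$, and the loss comes from closing the gaps.
\end{example}

\section{Applications to Littlewood's problem}
\label{sectionlittlewood}

For $x\in K$ let $\{x\}$ be $x$ minus its polynomial part. Irrational series
$\xi_1,\ldots,\xi_s\in K$ satisfy the \emph{Littlewood condition} if the
function
$$\Lambda(Q)=\deg Q+\deg\{Q\xi_1\}+\ldots+\deg\{Q\xi_s\}$$
is unbounded below on the nonzero polynomials $Q$. Davenport and Lewis
\cite{davenportlewis} showed that over an infinite field some pairs fail this
condition. Over finite fields it is not known whether all pairs satisfy it,
see \cite{hofer}. Classes of pairs which do are given in
\cite{adamczewskibugeaud}.

\begin{situation}
\label{littlewoodsit}
Let $r>1$ be a power of $q$, and let $\xi_1,\ldots,\xi_s\in K$ be irrational
with
$$D\xi_l=A_l\xi_l^r+B_l\,,\qquad A_l,B_l,D\in k[t],\quad A_lD\neq0\,.$$
Let $\eta$ be the largest of the degrees of $D,A_1,\ldots,A_s$. For
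$n\in\NN^s$, where $0\in\NN$, put $|n|=n_1+\ldots+n_s$ and define
$g_n\in\SL_{s+1}(K)$ by
$$g_n(Q,P_1,\ldots,P_s)=\big(t^{-|n|}Q,\ t^{n_1}(P_1-Q\xi_1),\ \ldots,\
t^{n_s}(P_s-Q\xi_s)\big)\,.$$
\end{situation}

Any tuple of quadratic series is of this form with $r=q$, because $1$ and
$\xi_l^q$ form a basis of $k(t,\xi_l)$ over $k(t)$. The next lemma is the usual
correspondence between Littlewood's problem and lattices, compare
\cite[Proposition 11.1]{ekl}.

\begin{lemma}
\label{dani}
The Littlewood condition holds if and only if the slopes $\mu(g_n)$,
$n\in\NN^s$, are unbounded.
\end{lemma}
\begin{proof}
Suppose that $\mu(g_n)=\mu\ge1$, and let $(Q,P_1,\ldots,P_s)$ be minimal. Then
$\deg Q\le|n|-\mu$ and $\deg(P_l-Q\xi_l)\le-n_l-\mu<0$. This forces $Q\neq0$
and gives $\Lambda(Q)\le-(s+1)\mu$.

Conversely let $\mu\ge1$, and suppose that $\Lambda(Q)\le-(s+1)^2\mu$. Solving
$s\mu$ linear equations in $s\mu+1$ unknowns, we find a polynomial $R\neq0$ of
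degree $\le s\mu$ with $\deg\{RQ\xi_l\}<-\mu$ for all $l$. Moreover
$$\Lambda(RQ)\le\Lambda(Q)+(s+1)\deg R\le-(s+1)\mu\,.$$
Put $n_l=-\deg\{RQ\xi_l\}-\mu\ge0$, and let $P_l$ be the polynomial part of
$RQ\xi_l$. Then $g_n(RQ,P_1,\ldots,P_s)$ has degree $\le-\mu$, so
$\mu(g_n)\ge\mu$.
\end{proof}

\begin{theorem}
\label{littlewood}
In Situation {\rm\ref{littlewoodsit}} put $c=\eta+s$ and
$\Delta=DA_1\cdots A_s$, and let $S$ be the number of Lemma {\rm\ref{count}}
for $\rho=s+1$. Then $\xi_1,\ldots,\xi_s$ satisfy the Littlewood condition if
and only if $\mu(g_n)>c$ for some $n\in\NN^s$ with all $n_l<r^S$. In
particular, the Littlewood condition is decidable for every pair of quadratic
series.
\end{theorem}
\begin{proof}
Let $M$ be the matrix which sends $(Q,P_1,\ldots,P_s)$ to
$$(DQ,\ A_1P_1+B_1Q,\ \ldots,\ A_sP_s+B_sQ)\,.$$
For $i\in I=\{0,\ldots,r-1\}^s$ put
$$h_i=\diag(Dt^{-|i|},A_1t^{i_1},\ldots,A_st^{i_s})\,.$$
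These matrices have determinant $\Delta$. Also $\deg h_i\le\eta+r-1$ and
$\deg h_i^{-1}\le s(r-1)$, so we are in Situation \ref{transitionsit}. The
identity
$$A_lP_l+B_lQ-DQ\xi_l=A_l(P_l-Q\xi_l^r)$$
shows that $g_{rn+i}M=h_ig_n^{(r)}$, that is $g_{rn+i}=\Phi_i(g_n)$, for all
$n\in\NN^s$. Hence the descendants of $g_0$ of depth $\le S$ are the $g_n$ with
all $n_l<r^S$, and every $g_n$ is a descendant of $g_0$. The equivalence now
follows from Theorem \ref{criterion} and Lemma \ref{dani}.

For a given $n$, the inequality $\mu(g_n)>c$ asks for a nonzero solution of a
finite linear system over $k$ in the coefficients of $Q$. So it can be tested.
\end{proof}

\begin{remark}
Both the finiteness of $k$ and the shape of the equations are essential to the
method. The first gives Lemma \ref{count}. The second makes the sequence of
bundles stable under Frobenius up to bounded modifications. A general algebraic
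series satisfies no such equation in rank two, and we do not know whether the
boundedness of its partial quotients is decidable.
\end{remark}

\end{document}
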